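\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qp}{{\mathbb Q_p}}
\newcommand{\Zp}{{\mathbb Z_p}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\RR}{\mathcal R}
\newcommand{\EE}{\mathcal E^{\dagger}}
\newcommand{\BB}{\mathcal B}
\newcommand{\bfD}{\mathbf D}
\newcommand{\bfN}{\mathbf N}
\newcommand{\mfA}{\mathfrak A}

\title[Supersingular Elliptic Curves over Tamely Ramified Fields]{Rational Points of Elliptic Curves over Tamely Ramified Fields, and Mazur's Conjecture for Primes with Supersingular Reduction}
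\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be an elliptic curve over $\Q$ without complex multiplication, and let $p\geq 5$ be a prime of good supersingular reduction. Let $F$ be a number field in which $p$ is totally and tamely ramified, and to fix ideas, suppose $\gcd([F:\Q],p-1)\leq 2$. (The field need not be Galois or solvable.) We prove that $E(F(\mu_{p^\infty}))$ is finitely generated, as Mazur conjectured. Nothing is assumed about Selmer groups, $L$-values, or $\mu$-invariants.

The main step is a theorem on Artin twists whose proof uses neither modularity nor an Euler system. When the ramification at $p$ is tame and does not come from an abelian extension of $\Qp$, we show that the projectors onto the $\pm$-local conditions have infinitely many poles in weight space. If the ranks were unbounded, these poles would force the $p$-adic logarithm of a global point to vanish.
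\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Mazur}, Mazur carried Iwasawa's methods over from class groups to Mordell--Weil groups. He conjectured that an abelian variety $A$ over a number field $F$ has a finitely generated group of points over the cyclotomic $\Zp$-extension $F_\infty$. If $A$ has good ordinary reduction above $p$, his control theorem proves this as soon as the $p$-primary Selmer group of $A/F$ is finite.

For an elliptic curve over $\Q$ and an abelian field $F$, Kato (\cite{Kato}) and Rohrlich (\cite{Rohrlich}) proved the conjecture without any hypothesis. Formulas of Kida's type carry such results up $p$-extensions when a $\mu$-invariant vanishes (\cite{PW}), and Beilinson--Flach elements treat certain two-dimensional Artin twists when an $L$-value is non-zero (\cite{KLZ}). For a general field $F$, there is neither an Euler system nor a non-vanishing theorem.

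At supersingular primes, even the control theorem fails. Perrin-Riou (\cite{PR}) found a substitute for it. Kobayashi (\cite{Kobayashi}), following Pollack's analytic work (\cite{Pollack}), saw that when $a_p=0$ the local conditions at the even layers and at the odd layers can be interpolated separately. This was extended by Sprung (\cite{Sprung}), by Lei, Loeffler and Zerbes (\cite{LLZ}), and by Lei and Ponsinet (\cite{LP}).

The starting point of this paper is the work of B.~D.~Kim (\cite{Kim}), who took up fields ramified at $p$. He bounded the ranks of a supersingular elliptic curve in $F_\infty/F$ assuming, among other things, that the local tower is abelian over $\Qp$ and that two characteristic power series are not divisible by a certain power of $p$. As in Mazur's theorem, the conclusion rests on a non-vanishing hypothesis.

Can the ranks be bounded over non-abelian fields with no hypothesis of this kind? We show that they can for a large class of fields, and that ramification at $p$ is what makes it possible. Recall that for $p\geq5$, good supersingular reduction over $\Qp$ implies $a_p=0$.

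\begin{theorem}[Theorem~\ref{fields}]\label{intro1}
Let $E/\Q$ be an elliptic curve without complex multiplication, and let $p$ be an odd prime of good reduction with $a_p(E)=0$. Let $F$ be a number field in which $p$ is tamely ramified. Suppose one of the following holds.
\begin{enumerate}
\item The prime $p$ is totally ramified in $F$, and every subfield of $F$ whose degree divides $p-1$ is abelian over $\Q$.
\item The group $G_\Q$ is doubly transitive on the embeddings of $F$, and some prime of $F$ above $p$ has residue degree $1$ and a ramification index which divides neither $p-1$ nor the ramification index of any other prime above $p$.
\end{enumerate}
Then $E(F(\mu_{Np^\infty}))$ is finitely generated for every $N\geq1$.
\end{theorem}

For example, (1) holds for every field defined by a $p$-Eisenstein polynomial of degree prime to $p(p-1)$. We can take $E=X_0(11)$, $p=19$, and the field defined by $x^5-19x+19$, whose Galois group is $S_5$.

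Theorem~\ref{intro1} follows from the theorem of Kato and Rohrlich, which accounts for the abelian subfields of $F$, and from the next theorem. The latter does not use modularity, and it allows mixed reduction types.

\begin{theorem}[Theorem~\ref{artin}]\label{intro2}
Let $k$ be a number field in which the odd prime $p$ splits completely. Let $E/k$ be an elliptic curve without complex multiplication which has good reduction above $p$. Let $\Sigma$ be the set of supersingular primes above $p$, and suppose $a_v(E)=0$ for $v\in\Sigma$. Let $\rho$ be an irreducible Artin representation of $G_k$. Suppose that the representation $\bigoplus_{v\in\Sigma}\rho|_{G_{k_v}}$ of $G_\Qp$ is tamely ramified, and that some character $\eta$ of inertia with $\eta^{p-1}\neq1$ occurs in it exactly once.

Then for every $N\geq 1$, the representation $\rho\otimes\chi$ occurs in $E(\overline k)\otimes\Qb$ for only finitely many finite-order characters $\chi$ of $\Gal(k(\mu_{Np^\infty})/k)$.
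\end{theorem}

The proof has two parts. First (Section~\ref{poles}), we study the projectors of local Iwasawa cohomology onto the $\pm$-conditions. In Kobayashi's setting, they are defined over the fraction field of the Iwasawa algebra. In ours they are not. We compute their polar parts exactly, and find poles at a set of rational weights which is dense in $\Zp$, with exponentially small residues. Over $\mathbb C$, series of this kind go back to Borel (\cite{Borel}).

Second (Section~\ref{finite}), we use the poles to construct a derivation which kills the Iwasawa algebra, and thus fixes the global cohomology, but moves the local condition in a direction of rank one. If the ranks were unbounded, differentiating the Selmer condition would show that a product of two elliptic logarithms is zero. This step is modelled on the familiar argument that $p$-adic heights vanish on universal norms. The $p$-adic analytic subgroup theorem then gives a contradiction. (Its use for the non-vanishing of such logarithms is well known; see for instance \cite{BSW}.) The $(\varphi,\Gamma)$-module tools we need are due to Fontaine, Herr, Cherbonnier, Colmez, Berger and others, and are stated in Section~\ref{modules}.

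The method has limits. It says nothing about Shafarevich--Tate groups, and gives no explicit bound for the rank. It also does not apply when the local fields are abelian over $\Qp$, which is the case studied in \cite{Kim}.

\section{Ramification Types}\label{types}

Throughout, $p$ is odd, and we fix an embedding $\Qb\subset\Qb_p$. We normalize $v(p)=1$ and $|p|=1/p$.

Let $\sigma$ be a representation of $G_\Qp$ with finite image, with coefficients in a finite extension $L\subset\Qb_p$ of $\Qp$, which we enlarge when convenient. Suppose $\sigma$ is tamely ramified. Then inertia acts through a cyclic group whose order $e$ is prime to $p$, and $\sigma$ is a sum of eigenspaces for inertia. Conjugation by Frobenius shows that the characters $\eta$ and $\eta^p$ occur equally often. A tame character $\eta$ of inertia extends to $G_\Qp$ if and only if $\eta^{p-1}=1$.

\begin{definition}
We say $\sigma$ is \emph{admissible} if it is tamely ramified, and some character $\eta$ of inertia with $\eta^{p-1}\neq1$ occurs in it exactly once.
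\end{definition}

For instance, every irreducible tame representation of dimension at least $2$ is admissible. Admissibility is preserved by taking duals, and by twisting by tamely ramified finite-order characters of $G_\Qp$.

In Sections~\ref{modules} and \ref{poles} we only assume that $\sigma$ is tamely ramified.

\section{Fontaine's modules for tamely ramified extensions}\label{modules}

\begin{notation}
\begin{enumerate}[(a)]
\item Write $\Gal(\Qp(\mu_{p^\infty})/\Qp)=\Delta\times\Gamma$ with $\Gamma\cong\Zp$. Let $\gamma\in\Gamma$ satisfy $\chi_{cyc}(\gamma)^{p-1}=1+p$. Put $X=\gamma-1$ and $\Lambda=\mathcal O_L[[X]][1/p]$.
\item $\RR$ is the Robba ring over $L$ in the variable $\pi$, $\EE$ is its subfield of bounded elements, and $\RR^+$ is its subring of power series. For an interval $I$, $\RR_I$ is the ring of analytic functions on the annulus $v(\pi)\in I$. We put $t=\log(1+\pi)$.
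\item $\RR(\Gamma)$, $\EE(\Gamma)$ and $\RR^+(\Gamma)$ are the same rings in the variable $X$.
\item $r_n=1/(p^{n-1}(p-1))$ for $n\geq0$. Note that $r_0-r_1=1$.
\item $V_E$ is the crystalline representation whose filtered module $D_E$ has a basis $\omega_0,\omega_1$ with $\varphi\omega_0=\omega_1$, $\varphi\omega_1=-\omega_0/p$, $\operatorname{Fil}^{-1}=D_E$, $\operatorname{Fil}^0=\Qp\omega_0$, $\operatorname{Fil}^1=0$. It is the rational Tate module of any elliptic curve over $\Qp$ with good reduction and $a_p=0$.
\item $V=V_E\otimes\sigma$ and $V'=V^*(1)\cong V_E\otimes\sigma^*$. Objects attached to $V'$ carry a prime.
\end{enumerate}
\end{notation}

The letter $\chi$ will denote a finite-order character of $\Gamma$. For $h\in\RR(\Gamma)$, the value $h(\chi)=h(\chi(\gamma)-1)$ is defined for all but finitely many $\chi$. If $h$ is a non-zero element of the field $\EE(\Gamma)$, then $h(\chi)\neq0$ for all but finitely many $\chi$.

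\subsection{An explicit model}

Let $\Phi_n$ be the $p^n$-th cyclotomic polynomial evaluated at $1+\pi$, and put
\[ \lambda_0=\prod_{n\text{ odd}}\frac{\Phi_n}p,\qquad \lambda_1=\prod_{n\geq2\text{ even}}\frac{\Phi_n}p, \]
so that $t=\pi\lambda_0\lambda_1$. By Berger's description (\cite{Berger}), $\lambda_0\omega_0$ and $\lambda_1\omega_1$ form a basis of $D^\dagger_{rig}(V_E)\subset\RR\otimes D_E$. Since
\[ \varphi(\lambda_0\omega_0)=\lambda_1\omega_1,\qquad \varphi(\lambda_1\omega_1)=-\Phi_1^{-1}\lambda_0\omega_0, \]
they also form a basis of the \'etale module $D^\dagger(V_E)$. This is the Wach module basis of \cite{BLZ} and \cite{LLZ}.

Next, let $u=-\prod_{\delta\in\Delta}\delta(\pi)\in\pi^{p-1}(1+\pi\Zp[[\pi]])$. The field of norms of the cyclotomic $\Zp$-extension of $\Qp$ is $\mathbb F_p((u))$. Since $\sigma$ is tame, it becomes trivial over $\mathbb F_q((u^{1/e}))$ for some $q\equiv1\pmod e$. We may assume $\Q_q\subset L$. Let $\theta$ be the character, of order $e$, by which tame inertia acts on $u^{1/e}$. For $b\in\frac1e\Z/\Z$, let $\sigma_b$ be the $\theta^{-eb}$-eigenspace of $\sigma$, and put
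\[ M_b=\{m\in\Q_q\otimes_\Qp\sigma \mid u^bm\text{ is fixed by }\Gal(\mathbb F_q((u^{1/e}))/\mathbb F_p((u)))\}. \]
Multiplication $\Q_q\otimes\sigma\to\sigma$ identifies $M_b$ with $\sigma_b$, and the Frobenius of $\Q_q$ gives an $L$-linear bijection $\varphi:M_b\to M_{pb}$. By the definition of $D^\dagger$, we have $D^\dagger(\sigma)=\bigoplus_b\EE u^bM_b$. Here $\Delta\times\Gamma$ fixes $M_b$, $\Delta$ fixes $u^b$, and
\[ \gamma(u^b)=(\gamma(u)/u)^b\,u^b,\qquad \varphi(u^b)=(\varphi(u)/u^p)^b\,u^{pb}, \]
the powers being given by the binomial series.

Put $D_b=D_E\otimes M_b$. For $I\subset(0,r_0)$, define
\[ \bfN_I=\bigoplus_b\RR_I\,u^bD_b,\qquad \bfD_I=\bigoplus_{b}\bigoplus_{i=0,1}\RR_I\,\lambda_iu^b\,(\omega_i\otimes M_b). \]
Both are stable under $\Delta\times\Gamma$, and $t\bfN_I\subset\bfD_I\subset\bfN_I$. The module $\bfD=D^\dagger_{rig}(V)$ is the union of the $\bfD_{(0,r)}$.

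\begin{lemma}\label{inward}
For $I\subset(0,r_0)$, we have operators $\varphi:\bfD_I\to\bfD_{I/p}$ and $\psi:\bfD_{I/p}\to\bfD_I$, and likewise for $\bfN$. If $h\in\bfD$ and $(\psi-1)h\in\bfD_{(0,r_0)}$, then $h\in\bfD_{(0,r_0)}$.
\end{lemma}

\begin{proof}
On $v(\pi)<r_1=r_0/p$ we have $|\varphi(\pi)/\pi^p-1|<1$. Hence $\Phi_1$ and $(\varphi(u)/u^p)^b$ are analytic units there. Also $\RR_{I/p}=\bigoplus_{j=0}^{p-1}(1+\pi)^j\varphi(\RR_I)$. Thus $\bfD_{I/p}=\bigoplus_j(1+\pi)^j\varphi(\bfD_I)$, which defines $\psi$. The same applies to $\bfN$.

If $h\in\bfD_{(0,r_n)}$ with $n\geq1$, then $h=\psi h-(\psi-1)h$ lies in $\bfD_{(0,r_{n-1})}$. The last claim follows by descending induction.
\end{proof}

The duality of $V$ and $V'$ gives a pairing $\bfD_I\times\bfD'_I\to\RR_I\,dt$. It is induced by
\[ (u^bd,\ u^{-b}d')\mapsto[d,d']\,dt/t \]
for perfect pairings $[\ ,\ ]:D_b\times D'_{-b}\to L$, and all other pairs of summands are orthogonal. Let $\{x,x'\}\in L$ be the residue of this differential form. It does not change when $I$ is shrunk, it is $\Gamma$-invariant, and $\varphi$ and $\psi$ are adjoint to each other for it.

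\subsection{Iwasawa cohomology}

Let $H$ and $H'$ be the Iwasawa cohomology groups $H^1_{Iw}$ of $V$ and $V'$ over the cyclotomic $\Zp$-extension of $\Qp$. We let $\Lambda$ act on $H'$ through $\gamma\mapsto\gamma^{-1}$. For a continuous character $\kappa$ of $\Gamma$, put $H_\kappa=H\otimes_{\Lambda,\kappa}\Qb_p$. Cohomology groups of twists are taken with $\Qb_p$-coefficients.

By Imai's theorem (\cite{Imai}), $V$ and $V'$ have no invariants over $\Qp(\mu_{p^\infty})$. With this, the following statements are known.

\begin{proposition}\label{known}
\begin{enumerate}[(a)]
\item We have $H=D^\dagger(V)^{\psi=1,\Delta}$. This $\Lambda$-module is free of rank $2\dim\sigma$. For every $\kappa$, we have $H_\kappa=H^1(\Qp,V(\kappa^{-1}))$ and $H'_\kappa=H^1(\Qp,V'(\kappa))$. The Tate pairings are interpolated by a perfect $\Lambda$-bilinear pairing $\langle\ ,\ \rangle:H\times H'\to\Lambda$.

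\item The operator $X$ is invertible on $\bfD^{\psi=0}$. For $h\in\RR(\Gamma)$ and $y\in\bfD^{\psi=0}$, the series $h(X)y$ converges in $\bfD_{(0,r]}$ for all small $r$. The map $1-\varphi$ induces isomorphisms
\[ \EE(\Gamma)\otimes_\Lambda H\cong D^\dagger(V)^{\psi=0,\Delta},\qquad \RR(\Gamma)\otimes_\Lambda H\cong\bfD^{\psi=0,\Delta}. \]

\item Extend $\langle\ ,\ \rangle$ to $\bfD^{\psi=0,\Delta}\times(\bfD')^{\psi=0,\Delta}$ by (b). After rescaling it by a unit of $\Lambda$,
\[ \res\Big(\langle y,y'\rangle\frac{dX}{1+X}\Big)=\{y,y'\}. \]

\item Let $\kappa$ be $L$-valued, and put $\gamma_\kappa=\kappa(\gamma)\gamma$. Then $H^1(\Qp,V'(\kappa))$ is computed by the pairs $(\alpha,\beta)$ of elements of $(\bfD')^\Delta$ with $(\gamma_\kappa-1)\alpha=(\varphi-1)\beta$, modulo the pairs $((\varphi-1)h,(\gamma_\kappa-1)h)$. The Tate pairing of $(\alpha,\beta)$ with the image of $x\in H$ is a non-zero constant times $\{x,\alpha\}$.

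\item Let $\chi$ have conductor $p^n$ with $n$ large. For $y\in\bfD_{(0,r_n]}$, let $\iota_n(y)\in\Qp(\mu_{p^n})\otimes D_{dR}(V)$ be the constant term in $t$ of $\varphi^{-n}(y)$. Put
\[ \ev_\chi(y)=\sum_{g\in\Gamma/\Gamma^{p^{n-1}}}\chi(g)^{-1}\iota_n(gy). \]
Then the composite of $H\to H_\chi$ with $\exp^*$ is a non-zero constant times $\ev_\chi$.
\end{enumerate}
\end{proposition}

For (a) and (e), see \cite{CC}, in particular Th\'eor\`emes II.1.3 and IV.2.1. For (b) and (c), see \cite[\S VI.1]{Colmez1} and \cite[\S V.1]{Colmez2}, and also \cite[Theorem 3.1.1, \S\S4.2--4.4]{KPX}.

Part (d) is Herr's description of cohomology and cup products (\cite{Liu}, \cite[\S2.3]{KPX}). Indeed, the class of $x$ is represented by a pair $(\alpha_x,x)$ with $\psi\alpha_x=0$, so the cup product is $\{x,\gamma_\kappa\alpha\}-\{\alpha_x,\varphi\beta\}=\{x,\alpha+(\varphi-1)\beta\}=\{x,\alpha\}$.

Put $\bar\sigma=\Qb_p\otimes_L\sigma$. Multiplication identifies $D_{dR}(V(\chi^{-1}))$, with $\Qb_p$-coefficients, with $D_E\otimes\bar\sigma$. We recall the following from \cite{BK}. The map $\exp^*:H_\chi\to\omega_0\otimes\bar\sigma$ is surjective, and its kernel $H_{\chi,f}$ is the space of Kummer classes. The elliptic logarithm gives an isomorphism $\log:H_{\chi,f}\to\bar\sigma$. The annihilator of $H_{\chi,f}$ is $H'_{\chi,f}$, and the Tate pairing of $x\in H_\chi$ and $x'\in H'_{\chi,f}$ is a non-zero constant times the natural pairing of $\exp^*x$ and $\log x'$.

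\begin{definition}
A class $w\in H_{\chi,f}$ is \emph{full} if $\log w$ has a non-zero component in every non-zero inertia eigenspace of $\bar\sigma$. We define full classes in $H'_{\chi,f}$ in the same way.
\end{definition}

\section{Kobayashi's decomposition, and its poles}\label{poles}

\subsection{The projectors, and the local conditions}

Let
\[ \mfA=\prod_b\End_L(D_b). \]
This algebra acts $\RR_I$-linearly on $\bfN_I$, commuting with $\Delta\times\Gamma$. For $g\in\mfA$, put $g^\varphi=\varphi^{-1}g\varphi\in\mfA$. Then $g\varphi=\varphi g^\varphi$ and $\psi g=g^\varphi\psi$.

In general $g$ does not preserve $\bfD_I$. However, $\nabla=\log\gamma$ acts on $\bfN_I$ as a constant times $t(1+\pi)\frac{d}{d\pi}$, so $\nabla\bfN_I\subset t\bfN_I\subset\bfD_I$. Thus $\nabla g$ is a continuous endomorphism of $\bfD_I$ which commutes with $\gamma$ and preserves the kernel of $\psi$. It is therefore an $\RR(\Gamma)$-linear endomorphism of $\bfD^{\psi=0,\Delta}=\RR(\Gamma)\otimes H$. On this module, $\nabla$ is multiplication by $\ell=\log(1+X)$.

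\begin{definition}
\begin{enumerate}[(a)]
\item Let $\Theta(g)=\ell^{-1}\nabla g$. Since $\nabla$ commutes with $\mfA$, this is a homomorphism of unital $L$-algebras
\[ \Theta:\mfA\to\End_\Lambda(H)\otimes_\Lambda\RR(\Gamma)[1/\ell]. \]
\item Let $\varepsilon_{b,i}\in\mfA$ be the projection onto $\omega_i\otimes M_b$. Put $1_b=\varepsilon_{b,0}+\varepsilon_{b,1}$ and $P_i=\sum_b\varepsilon_{b,i}$.
\end{enumerate}
\end{definition}

Note that $P_i^\varphi=P_{1-i}$. The projection $\varepsilon_{b,i}$ does preserve $\bfD_I$ and $D^\dagger(V)$, and $\Theta(\varepsilon_{b,i})$ is simply its restriction to $\bfD^{\psi=0,\Delta}$. By Proposition~\ref{known}(b), the matrix of $\Theta(\varepsilon_{b,i})$ has entries in $\EE(\Gamma)$.

From now on, we regard elements of $H'$ as linear forms on $H$.

\begin{proposition}\label{interpolate}
The idempotent $\Theta(\varepsilon_{b,i})$ has rank $\dim M_b$. Moreover, let $\chi$ have conductor $p^n$ with $n$ large, and let $i\equiv n+1\pmod2$.
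\begin{enumerate}[(a)]
\item $H_{\chi,f}$ is the image of $\Theta(P_i)(\chi)$.
\item If $w\in H_{\chi,f}$ and $w'\in H'_{\chi,f}$ are full and $M_b\neq0$, then $\Theta(1_b)(\chi)w\neq0$ and $w'\circ\Theta(1_b)(\chi)\neq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $x\in H$ and $y=(1-\varphi)x$. Since $\iota_n\varphi=\iota_{n-1}$, we have $\ev_\chi(x)=\ev_\chi(y)$. The map $\ev_\chi$ is continuous, and $\ev_\chi\circ\gamma=\chi(\gamma)\ev_\chi$. So for a fixed $h\in\RR(\Gamma)$ and large $n$, Proposition~\ref{known}(b) gives $\ev_\chi(hy)=h(\chi)\ev_\chi(y)$. We apply this to a basis of $H$ and the finitely many matrix entries of the $\Theta(\varepsilon_{b,j})$. By Proposition~\ref{known}(e), up to a non-zero constant,
\[ \exp^*\big(\Theta(\varepsilon_{b,j})(\chi)\,x\big)=\ev_\chi(\varepsilon_{b,j}y). \]

The element $\varepsilon_{b,j}y$ and its $\Gamma$-conjugates are sums of terms $f\lambda_ju^b\,\omega_j\otimes m$ with $m\in M_b$. If $j=i$, then $\iota_n$ kills such a term, because $\Phi_n$ divides $\lambda_i$. If $j=1-i$, then $\varphi^{-n}\omega_j\in\Qp\omega_0$ and $\varphi^{-n}m\in M_{p^{-n}b}$. Hence $\exp^*$ kills the image of $\Theta(P_i)(\chi)$, and induces maps
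\begin{equation}\label{pieces}
\exp^*:\ \im\Theta(\varepsilon_{b,1-i})(\chi)\longrightarrow\omega_0\otimes\bar\sigma_{p^{-n}b}.
\end{equation}

These are surjective because $\exp^*$ is. Using both parities of $n$, we see that every $\Theta(\varepsilon_{b,j})$ has rank at least $\dim M_b$. The ranks add up to $2\dim\sigma$, so equality holds, and the maps (\ref{pieces}) are isomorphisms. This proves (a).

The form $w'$ is a non-zero constant times the pairing of $\exp^*(\cdot)$ with $\log w'$, so (\ref{pieces}) also proves (b) for $w'$. The projections $1_b$ of $\bfD$ and $1_{-b}$ of $\bfD'$ are adjoint for $\{\ ,\ \}$, hence for $\langle\ ,\ \rangle$ by Proposition~\ref{known}(c). So (b) for $w$ follows by exchanging $V$ and $V'$.
\end{proof}

\subsection{Expansions on the inner annulus}

By Lemma~\ref{inward}, every $x\in H$ lies in $\bfD_{(0,r_0)}$. In particular, it can be restricted to $J_0=(r_1,r_0)$. On this annulus $t$ is a coordinate, $\lambda_0$ and $\lambda_1$ are units, and $|t^{p-1}/u-1|<1$.

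\begin{notation}
\begin{enumerate}[(a)]
\item For $\nu\in\frac1e\Z$, let $z^\nu=(t^{p-1}/u)^\nu u^\nu$. It is fixed by $\Delta$, and $\gamma z^\nu=(1+p)^\nu z^\nu$.
\item For $s\in\Zp$, let $X_s=(1+p)^s-1$. Then $|X_s-X_{s'}|=|p||s-s'|$.
\item For $s\in\Q$, let $\|s\|$ be $1$ plus the real absolute value of $s$.
\end{enumerate}
\end{notation}

Every $x\in\bfD_{J_0}^\Delta$ has a unique expansion
\[ x=\sum_{\nu\in\frac1e\Z}z^\nu c_\nu(x),\qquad c_\nu(x)\in D_\nu. \]
For $h\in L[X]$, we have $c_\nu(hx)=h(X_\nu)c_\nu(x)$. Computing the residue in the coordinate $t$ gives
\begin{equation}\label{parseval}
\{x,x'\}=\sum_\nu[c_\nu(x),c'_{-\nu}(x')].
\end{equation}
Convergence means that $|c_\nu(x)|p^{-(p-1)\nu r}\to0$ for every $r\in J_0$. Since $J_0$ has length $1$, we can use radii for $x$ and $x'$ which differ by $1/(p-1)$, in either order. This gives
\begin{equation}\label{decay}
|c_\nu(x)|\cdot|c'_{-\nu}(x')|=O(p^{-\|\nu\|}).
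\end{equation}

\begin{proposition}\label{polar}
For $g\in\mfA$, $x\in H$ and $x'\in H'$,
\[ \ell\cdot\langle\Theta(g)x,x'\rangle\equiv\sum_{\nu\in\frac1e\Z}\frac{(1+X_\nu)\,\ell(X_\nu)\,[(g-g^\varphi)c_\nu(x),c'_{-\nu}(x')]}{X-X_\nu}\pmod{\RR^+(\Gamma)}. \]
\end{proposition}

\begin{proof}
Let $y=(1-\varphi)x$ and $y'=(1-\varphi)x'$. Since $\psi(\nabla gy)=0$ and $\psi x'=x'$,
\begin{align*}
\{\nabla gy,y'\}=\{\nabla gy,x'\}&=\{\nabla gx,x'\}-\{\varphi(\nabla g^\varphi x),x'\}\\
&=\{\nabla(g-g^\varphi)x,x'\}.
\end{align*}
The last residue can be computed on $J_0$ by (\ref{parseval}). Replace $x$ by $hx$ with $h\in L[X]$, and apply Proposition~\ref{known}(c). We obtain
\[ \res\Big(h\,\ell\,\langle\Theta(g)x,x'\rangle\frac{dX}{1+X}\Big)=\sum_\nu h(X_\nu)\,\ell(X_\nu)\,[(g-g^\varphi)c_\nu(x),c'_{-\nu}(x')]. \]
By (\ref{decay}), the series in the statement converges for $|X|>1/p$, and it has the same residue against $h\,dX/(1+X)$. Taking $h=(1+X)X^j$ for $j\geq0$, we see that the difference contains no negative power of $X$.
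\end{proof}

\subsection{Non-vanishing of the residues}

This is where the ramification enters.

\begin{proposition}\label{nonzero}
Suppose $M_\nu\neq0$ and $(p-1)\nu\notin\Z$. Then $c_\nu$ is non-zero on $H$, and $c'_{-\nu}$ is non-zero on $H'$.
\end{proposition}

\begin{proof}
By symmetry, it is enough to treat $c_\nu$. Choose a non-zero $d'\in D'_{-\nu}$, and put $f=z^{-\nu}d'\in\bfD'_{J_0}$. Define $\kappa$ by $\kappa(\gamma)=(1+p)^\nu$, so that $\gamma_\kappa f=f$. We will attach a cohomology class to $f$.

For $n\geq1$, let $J_n=(r_{n+1},r_n)$ and $I_n=(r_{n+1},r_{n-1})$. The annuli $I_n$ cover $(0,r_0)$, and their only overlaps are $I_n\cap I_{n+1}=J_n$. An open annulus has no higher coherent cohomology. So there are $\Delta$-invariant elements $F_n\in\bfD'_{I_n}$ with
\[ F_{n+1}-F_n=\varphi^nf\quad\text{on }J_n\qquad(n\geq1). \]
Put $F_0=F_1-f\in\bfD'_{J_0}$, so that this also holds for $n=0$.

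The elements $\varphi F_n-F_{n+1}$ agree on overlaps, and so do the elements $(\gamma_\kappa-1)F_n$. They glue to $\alpha\in\bfD'_{(0,r_1)}$ and $\beta\in\bfD'_{(0,r_0)}$ respectively, and $(\gamma_\kappa-1)\alpha=(\varphi-1)\beta$.

For $x\in H$, we compute $\{x,\alpha\}$ on $J_1$, where $\alpha=\varphi F_0-F_1$. Since $\psi x=x$ and $F_1$ is analytic on $I_1\supset J_0\cup J_1$, both terms can be moved to $J_0$:
\[ \{x,\alpha\}=\{x,F_0\}-\{x,F_1\}=-\{x,f\}=-[c_\nu(x),d']. \]

Suppose $c_\nu$ vanishes on $H$. By Proposition~\ref{known}(a) and (d), there is $h\in(\bfD')^\Delta$ with $\alpha=(\varphi-1)h$ and $\beta=(\gamma_\kappa-1)h$. Then $(1-\psi)h=\psi\alpha$, so $h\in\bfD'_{(0,r_0)}$ by Lemma~\ref{inward}. Subtracting $h$ from every $F_n$, we may assume $\alpha=\beta=0$.

Now $F_0$ and $F_1$ are fixed by $\gamma_\kappa$, so on $J_0$ both lie in $z^{-\nu}D'_{-\nu}$. By analytic continuation, $F_1$ lies in the summand of index $-\nu$ on all of $I_1$. On the other hand, on $J_1$ it equals $\varphi F_0$, which lies in the summand of index $-p\nu$. These summands are different because $(p-1)\nu\notin\Z$. Hence $F_1=0$ and $F_0=0$. This gives $f=0$, a contradiction.
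\end{proof}

\section{Borel Series, a Derivation, and Finiteness of Ranks}\label{finite}

\subsection{Borel series}

If $m$ is prime to $p$ and $s\neq s'$ lie in $\frac1m\Z$, then $m(s-s')$ is a non-zero integer, so
\begin{equation}\label{liouville}
|s-s'|\geq\frac1{m(\|s\|+\|s'\|)}.
\end{equation}

\begin{lemma}\label{spacing}
Let $m$ be a multiple of $e$ which is prime to $p$. Suppose $s,s_1,s_2,\ldots\in\frac1m\Z$ satisfy $|s_j-s|\leq p^{-j}$ and $\|s_j\|=O(p^j)$. Then there is $C>0$ such that $|s_j-\mu|\geq C/\|\mu\|$ for all $j$ and all $\mu\in\frac1e\Z\setminus\{s,s_j\}$.
\end{lemma}

\begin{proof}
If $|s-\mu|>p^{-j}$, then $|s_j-\mu|=|s-\mu|$, and we apply (\ref{liouville}) to $s$ and $\mu$. Otherwise the same inequality gives $p^j=O(\|\mu\|)$. Then $\|s_j\|=O(\|\mu\|)$, and we apply (\ref{liouville}) to $s_j$ and $\mu$.
\end{proof}

\begin{definition}
Let $\Omega$ be the complement of $p\Zp$ in the open unit disc of $\mathbb C_p$. Let $\BB$ be the set of functions on $\Omega$ of the form
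\[ f=f_0+\sum_{\nu\in\frac1e\Z}\ \sum_{n=1}^{n_0}\frac{a_{\nu,n}}{(X-X_\nu)^n}, \]
where $f_0\in\RR^+(\Gamma)$, $n_0\geq1$, and the $a_{\nu,n}\in L$ tend to $0$ faster than any power of $1/\|\nu\|$.
\end{definition}

The set $\BB$ is a ring. Indeed, by (\ref{liouville}), the partial fraction coefficients of $(X-X_\nu)^{-n}(X-X_\mu)^{-n'}$ grow at most polynomially in $\|\nu\|$ and $\|\mu\|$. Also, $f_0/(X-X_\nu)^n$ is the sum of its principal part and an element of $\RR^+(\Gamma)$, and both are bounded independently of $\nu$.

The elements of $\BB$ are rigid analytic on $\Omega$, which is an increasing union of connected affinoids. So restriction to $1/p<|X|<1$ embeds $\BB$ in $\RR(\Gamma)$. In particular, $\BB$ is a domain.

Let $\mathcal S=\Z_{(p)}\setminus\frac1e\Z$. For $s\in\mathcal S$, the series for $f$ converges at $X=X_s$ by (\ref{liouville}). If $|\xi|\notin p^\Z$, then $|X_s+\xi-X_\nu|\geq|X_s-X_\nu|$ for all $\nu$. Hence $f(X_s)$ is the limit of $f(X_s+\xi)$ as such $\xi$ tend to $0$. It follows that $f\mapsto f(X_s)$ is a well-defined ring homomorphism $\BB\to L$. It extends to $\BB[1/\ell]$, because $\ell(X_s)=s\log(1+p)\neq0$.

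\begin{lemma}\label{detect}
If $f\in\BB[1/\ell]$ is non-zero, then $f(X_s)\neq0$ for some $s\in\mathcal S$.
\end{lemma}

\begin{proof}
We may assume $f\in\BB$. If every $a_{\nu,n}$ is $0$, then $f=f_0$ has only finitely many zeros in $p\Zp$.

Otherwise, choose $\nu$ at which the principal part is non-zero. Choose a prime $m'\nmid ep$, and put $s_j=\nu+p^j/m'\in\mathcal S$. As $j\to\infty$, the value of this principal part at $X_{s_j}$ is unbounded. By Lemma~\ref{spacing}, the sum of all the other terms is bounded.
\end{proof}

\subsection{A derivation which moves the local conditions}

\begin{assumption}
In this subsection $\sigma$ is admissible. We fix $a\in\frac1e\Z/\Z$ with $pa\neq a$ and $\dim M_a=\dim M_{pa}=1$.
\end{assumption}

Fix a basis of $H$, and the dual basis of $H'$. Let $\BB_0$ be the ring generated by $\RR^+(\Gamma)$, $1/\ell$, and the matrix entries of all the $\Theta(g)$. By Proposition~\ref{polar} and (\ref{decay}), $\BB_0\subset\BB[1/\ell]$.

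For $s\in\mathcal S$, put $H_s=H/(X-X_s)H$. Evaluation at $X_s$ gives a representation $\Theta_s:\mfA\to\End_L(H_s)$. Put $H_{s,b}=\Theta_s(1_b)H_s$. The rank of an idempotent is its trace, so Proposition~\ref{interpolate} shows that $H_{s,a}$ and $H_{s,pa}$ are planes. Each of them is the sum of a line in $\im\Theta_s(P_0)$ and a line in $\im\Theta_s(P_1)$.

\begin{proposition}\label{derivation}
Let $s\in\mathcal S$. There is an $L$-linear map $\partial:\BB_0\to L$ with the following properties.
\begin{enumerate}[(a)]
\item It vanishes on $\RR^+(\Gamma)$, and $\partial(f_1f_2)=f_1(X_s)\partial f_2+f_2(X_s)\partial f_1$.
\item There are an ordering $(b,b')$ of $\{a,pa\}$ and an isomorphism $T:H_{s,b}\to H_{s,b'}$ such that, after extending $T$ by $0$ on the other summands of $H_s$, we have for $i=0,1$
\[ T\,\Theta_s(P_i)=\Theta_s(P_{1-i})\,T,\qquad \partial\Theta(P_i)=T\,\Theta_s(P_i)-\Theta_s(P_i)\,T. \]
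\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1.} We construct $\partial$. Choose $\nu_j\in a+\Z$ with $|\nu_j-s|\leq p^{-j}$ and $\|\nu_j\|=O(p^j)$. Since $s\notin\frac1e\Z$, we have $\|\nu_j\|\to\infty$.

Regard $c_{\nu_j}$ and $c'_{-\nu_j}$ as matrices over $L$, by evaluating them on the fixed bases. They are non-zero by Proposition~\ref{nonzero}. Divide them by entries $\beta_j$ and $\beta'_j$ of largest absolute value. By compactness, after passing to a subsequence,
\[ c_{\nu_j}/\beta_j\to c\neq0,\qquad c'_{-\nu_j}/\beta'_j\to c'\neq0. \]
We view $c$ as a map $H_s\to D_a$, and the transpose of $c'$ as a map $c^*:D_a\to H_s$.

By (\ref{decay}), $\delta_j=\beta_j\beta'_j$ tends to $0$. Choose $\xi_j\in\mathbb C_p$ with $|\xi_j|\notin p^\Z$ and $|\xi_j|$ within a bounded factor of $|\delta_j|^{2/3}$. Then
\[ \xi_j\to0,\qquad \delta_j/\xi_j\to0,\qquad \xi_j^2/\delta_j\to0. \]
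Put $Y_j=X_{\nu_j}+\xi_j$, which lies in $\Omega$ for large $j$. We claim that for every $f\in\BB_0$, we have $f(Y_j)\to f(X_s)$, and the limit
\[ \partial f=\frac{-1}{(1+X_s)}\lim_j\frac{\xi_j^2}{\delta_j}\,\frac{df}{dX}(Y_j) \]
exists in $L$. By the Leibniz rule, it is enough to check this on generators.

For $f\in\RR^+(\Gamma)$ and $f=1/\ell$ it is clear, and $\partial f=0$. Let $f$ be an entry of $\ell\,\Theta(g)$, and consider its expansion in Proposition~\ref{polar}. For $\mu\neq\nu_j$, Lemma~\ref{spacing} gives
\[ |Y_j-X_\mu|\geq|X_{\nu_j}-X_\mu|\geq C/\|\mu\|. \]
So by (\ref{decay}), the regular part and the terms with $\mu\neq\nu_j$ together tend to $f(X_s)$, and their derivatives at $Y_j$ stay bounded. The term with $\mu=\nu_j$ is $O(\delta_j/\xi_j)$ at $Y_j$, so it tends to $0$. Its derivative is $-\xi_j^{-2}$ times its residue, and this alone contributes to $\partial f$. This proves the claim and (a), and shows that
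\[ \partial\Theta(g)=c^*\circ(g-g^\varphi)|_{D_a}\circ c. \]

\emph{Step 2.} We determine the shape of this map. Identify $D_{pa}$ with $D=D_a$ through $\varphi$. Writing $g=(g_b)_b$, we then have $\partial\Theta(g)=c^*(g_a-g_{pa})c$. The planes $H_{s,a}$ and $H_{s,pa}$ are modules over $\End(D)\cong M_2(L)$, so we may identify each of them with $D$.

By (a), $g\mapsto\partial\Theta(g)$ is a derivation of $\mfA$ with values in $\End(H_s)$. Since $\mfA$ is a product of matrix algebras, it is inner: $\partial\Theta(g)=U\Theta_s(g)-\Theta_s(g)U$ for some $U$. Taking the block from $H_{s,b}$ to $H_{s,b'}$, we get
\begin{equation}\label{block}
c^*_{b'}(g_a-g_{pa})c_b=U_{b'b}\,g_b-g_{b'}\,U_{b'b}\qquad\text{for all }g\in\mfA.
\end{equation}

If $\{b,b'\}\neq\{a,pa\}$, then one of $g_a,g_{pa}$ does not occur on the right. In that case $c^*_{b'}\End(D)c_b=0$, so $c^*_{b'}=0$ or $c_b=0$. Since $c$ and $c^*$ are non-zero, there is exactly one pair $(b,b')$ with $c_b\neq0$ and $c^*_{b'}\neq0$, and it is an ordering of $\{a,pa\}$. All other blocks of $\partial\Theta(g)$ vanish.

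Put $T=U_{b'b}$ for this pair, so that $\partial\Theta(g)=T\Theta_s(g)-\Theta_s(g)T$. Varying $g_b$ and $g_{b'}$ separately in (\ref{block}) gives
\[ Th=\pm c^*_{b'}hc_b=hT\qquad\text{for all }h\in\End(D). \]
So $T$ is a non-zero scalar under our identifications. Finally, $P_i^\varphi=P_{1-i}$ means that $(P_i)_b=(P_{1-i})_{b'}$ in $\End(D)$. This gives (b).
\end{proof}

We can now prove the main local result.

\begin{theorem}\label{local}
Let $\sigma$ be admissible. Let $W\subset H$ and $W'\subset H'$ be $\Lambda$-submodules with $\langle W,W'\rangle=0$. Let $W_\chi\subset H_\chi$ and $W'_\chi\subset H'_\chi$ be the subspaces they span. Then there are only finitely many $\chi$ for which both $W_\chi\cap H_{\chi,f}$ and $W'_\chi\cap H'_{\chi,f}$ contain a full class.
\end{theorem}

\begin{proof}
Since $\Lambda$ is a principal ideal domain, we may enlarge $W$ and $W'$ to their saturations, which are direct summands. Suppose there are infinitely many such $\chi$. Then infinitely many of them have conductor $p^n$ with $n$ of one fixed parity. Let $i\equiv n+1\pmod 2$, and put $P=\Theta(P_i)$.

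Consider the $\EE(\Gamma)$-vector spaces
\[ K=\{w\in\EE(\Gamma)\otimes W\mid Pw=w\},\qquad K'=\{w'\in\EE(\Gamma)\otimes W'\mid w'P=0\}. \]
They are defined by linear equations over $\BB_0\cap\EE(\Gamma)$. So they have bases whose coordinates, with respect to $\Lambda$-bases of $W$ and $W'$, lie in this ring. A non-zero minor over $\EE(\Gamma)$ is non-zero at all but finitely many $\chi$. Hence, by Proposition~\ref{interpolate}(a), these bases specialize to bases of $W_\chi\cap H_{\chi,f}$ and $W'_\chi\cap H'_{\chi,f}$ for almost all $\chi$ of our parity.

By Proposition~\ref{interpolate}(b), we can therefore find $w\in K$ and $w'\in K'$, with coordinates in $\BB_0$, such that
\[ \Theta(1_a)w,\qquad\Theta(1_{pa})w,\qquad w'\Theta(1_a),\qquad w'\Theta(1_{pa}) \]
are all non-zero. Choose a non-zero coordinate of each, and apply Lemma~\ref{detect} to their product. We obtain $s\in\mathcal S$ such that all four remain non-zero at $X_s$. A subscript $s$ will denote evaluation at $X_s$.

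Let $\partial$, $T$ and $(b,b')$ be as in Proposition~\ref{derivation}. Because $\partial$ kills $\Lambda$, the vector $\partial w$ lies in the image of $W$ in $H_s$. Since $W$ and $W'$ are orthogonal, $w'_s(\partial w)=0$. Applying $\partial$ to $Pw=w$ gives
\[ (\partial P)w_s=(1-P_s)\,\partial w. \]
Now apply $w'_s$. Since $w'_sP_s=0$, the right side becomes $w'_s(\partial w)=0$. The left side becomes $w'_s(TP_s-P_sT)w_s=w'_s(Tw_s)$. Thus
\[ w'_s(Tw_s)=0. \]

But $w_s$ has a non-zero component in $H_{s,b}$, so $Tw_s\neq0$. By Proposition~\ref{derivation}(b), $Tw_s$ spans the line $H_{s,b'}\cap\im\Theta_s(P_{1-i})$. The form $w'_s$ also kills the complementary line $H_{s,b'}\cap\im\Theta_s(P_i)$. So it vanishes on $H_{s,b'}$, contrary to the choice of $s$.
\end{proof}

\subsection{Bounds for the global ranks}

We use the $p$-adic analytic subgroup theorem (\cite{FP}) in the following form. Let $A$ be an abelian variety over $\Qb$, and let $\mathfrak v$ be a $\Qb$-subspace of its Lie algebra. If the $p$-adic logarithm of a non-torsion point $Q\in A(\Qb)$ lies in $\mathfrak v\otimes\mathbb C_p$, then $Q$ lies in an algebraic subgroup whose Lie algebra is contained in $\mathfrak v$.

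\begin{lemma}\label{transcendence}
Let $E/\Qb$ be an elliptic curve without complex multiplication. For any embedding $\Qb\to\Qb_p$, the linear extension $\log:E(\Qb)\otimes_\Z\Qb\to\Qb_p$ of the elliptic logarithm is injective.
\end{lemma}

\begin{proof}
Suppose $Q_1,\ldots,Q_r$ are independent over $\Z$, and their logarithms are dependent over $\Qb$. Then $(Q_1,\ldots,Q_r)$ lies in a proper algebraic subgroup of $E^r$. Since $\End(E)=\Z$, this contradicts their independence.
\end{proof}

\begin{theorem}\label{artin}
Let $k$, $E$, $\Sigma$ and $\rho$ be as in Theorem~\ref{intro2}, so that $\sigma=\bigoplus_{v\in\Sigma}\rho|_{G_{k_v}}$ is admissible. Then $\rho\otimes\chi$ occurs in $E(\overline k)\otimes\Qb$ for only finitely many finite-order characters $\chi$ of $\Gal(k(\mu_{Np^\infty})/k)$.
\end{theorem}

\begin{proof}
Let $k_\infty/k$ be the cyclotomic $\Zp$-extension. Since $p$ splits completely, its Galois group is $\Gamma$, and it is totally ramified above $p$. Each character in the statement is the product of a character of $\Gamma$ and one of finitely many Dirichlet characters which are tame at $p$. Twisting by the latter preserves admissibility, so we need only consider characters of $\Gamma$.

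Put $\mathcal V=V_pE\otimes\rho$ and $\mathcal V'=\mathcal V^*(1)$. Then $\bigoplus_{v\in\Sigma}\mathcal V|_{G_{k_v}}\cong V$. For an ordinary prime $v\mid p$, let $\mathcal V_v^+\subset\mathcal V$ be the subspace given by the formal group. Let $S$ be a finite set of places containing those above $p\infty$ and those where $\mathcal V$ is ramified. Define
\[ \mathbb S=\ker\Big(H^1_{Iw}(G_{k,S},\mathcal V)\to\bigoplus_{v\mid p,\ v\notin\Sigma}H^1_{Iw}(k_v,\mathcal V/\mathcal V_v^+)\Big), \]
with Iwasawa cohomology taken along $k_\infty/k$. Let $W\subset H$ be the image of $\mathbb S$ under localization at $\Sigma$. Define $W'\subset H'$ from $\mathcal V'$ in the same way.

At $v\nmid p$, the local Iwasawa cohomology is $\Lambda$-torsion. At an ordinary prime, the subspaces given by the formal group are orthogonal under the Weil pairing. So global reciprocity gives $\langle W,W'\rangle=0$.

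All these cohomology groups are finitely generated over $\Lambda$. Hence for all but finitely many $\chi$, specialization identifies them with the cohomology of the twists by $\chi^{-1}$, and commutes with forming the kernel $\mathbb S$. Kummer classes map to $0$ in $H^1(k_v,(\mathcal V/\mathcal V_v^+)(\chi^{-1}))$, because the formal group has finite index in the local points. Therefore, for almost all $\chi$, the Kummer map followed by localization at $\Sigma$ gives
\[ (E(\overline k)\otimes\rho\chi^{-1})^{G_k}\to W_\chi\cap H_{\chi,f},\qquad (E(\overline k)\otimes\rho^*\chi)^{G_k}\to W'_\chi\cap H'_{\chi,f}, \]
where $\rho$ is taken over $\Qb$ on the left.

We claim that these maps send non-zero elements to full classes. Fix $v\in\Sigma$, and choose a $\Qb$-basis $e_1,\ldots,e_m$ of $\rho$ consisting of eigenvectors for inertia at $v$. A non-zero invariant $\sum Q_j\otimes e_j$ is a non-zero equivariant map $\rho^*\chi\to E(\overline k)\otimes\Qb$. This map is injective because $\rho$ is irreducible, so every $Q_j$ is non-zero. By Lemma~\ref{transcendence}, every coordinate of $\sum\log_v(Q_j)\,e_j$ is non-zero. As this holds for all $v\in\Sigma$, the class is full. The argument for $\rho^*\chi$ is the same.

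Finally, a rational representation of a finite group is self-dual, so the two spaces of invariants have the same dimension. By Theorem~\ref{local}, they vanish for all but finitely many $\chi$. The second of them is $\operatorname{Hom}_{G_k}(\rho\chi^{-1},E(\overline k)\otimes\Qb)$, so the theorem follows.
\end{proof}

\begin{theorem}\label{fields}
Let $E$, $p$ and $F$ be as in Theorem~\ref{intro1}. Then $E(F(\mu_{Np^\infty}))$ is finitely generated for every $N\geq1$.
\end{theorem}

\begin{proof}
Let $\Pi$ be the permutation representation of $G_\Q$ on the embeddings of $F$. It is tame at $p$. We first show that each irreducible constituent $\rho$ of $\Pi$ is either one-dimensional or admissible at $p$.

In case (1), a generator of inertia acts on the embeddings as a single cycle. So every character of inertia occurs in $\Pi$ at most once. Suppose $\rho$ is not admissible at $p$. Then all its inertia characters have order dividing $p-1$, so the ramification index of $p$ in the field $K_\rho$ cut out by $\rho$ divides $p-1$. The field $F_0=F\cap K_\rho$ is totally ramified at $p$, so its degree divides $p-1$, and it is abelian by hypothesis. Now $\rho$ has a non-zero vector fixed by $G_F$, hence by $G_FG_{K_\rho}=G_{F_0}$. Thus $\rho$ is one-dimensional.

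In case (2), $\Pi=1\oplus\rho$ with $\rho$ irreducible. A prime of $F$ with ramification index $e'$ and residue degree $f'$ contributes $f'$ inertia orbits of length $e'$. So a character whose order is the ramification index of the distinguished prime occurs in $\Pi$ exactly once. Its order does not divide $p-1$, so it occurs in $\rho$, and $\rho$ is admissible at $p$.

The rank of $E(F(\mu_{Np^\infty}))$ is at most
\[ \sum_\rho\sum_\chi\dim\operatorname{Hom}_{G_\Q}(\rho\otimes\chi,E(\Qb)\otimes\Qb), \]
where $\rho$ runs over the constituents of $\Pi$ with multiplicity, and $\chi$ over the finite-order characters of $\Gal(\Q(\mu_{Np^\infty})/\Q)$. Each term is finite by the Mordell--Weil theorem. Only finitely many terms are non-zero, by Theorem~\ref{artin} when $\rho$ is admissible at $p$, and by the theorem of Kato and Rohrlich (\cite[Theorem 14.4]{Kato}) when $\rho$ is one-dimensional. So the rank is finite, and it is attained over some finite layer $F'$.

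By \cite{Imai}, the torsion subgroup of $E(F(\mu_{Np^\infty}))$ is finite, say of order $m$. If $Q\in E(F(\mu_{Np^\infty}))$ and $g\in G_{F'}$, then $gQ-Q$ is torsion. Hence $mQ\in E(F')$. Thus multiplication by $m$ has finite kernel and finitely generated image, and the theorem follows.
\end{proof}

\end{document}
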